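# The infinitesimal generator of the supercritical stochastic Burgers equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fractional stochastic Burgers equation with white noise invariant measure is well posed on the circle for every order of dissipation $0<\theta\le1$, and also without dissipation. For $\theta<3/4$ the equation is supercritical. We show that the vanishing viscosity approximations converge, and we give a core for the generator of the limit. The limit is the unique solution of the martingale problem that satisfies a convexity condition, which plays the role of an entropy condition. Its law depends Lipschitz continuously on the dissipation, uniformly in the volume. It follows that the stationary KPZ fixed point is the infinite volume limit of the inviscid solution. It is also the limit of the fractional equation at small scales if $\theta<3/4$, at large coupling if $\theta=3/4$, and at large scales if $\theta>3/4$.

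## 1 Introduction

The fractional stochastic Burgers equation
$$\partial_tu=-(-\Delta)^\theta u+\partial_xu^2+\sqrt2(-\Delta)^{\theta/2}\xi,\tag{1.1}$$
where $\xi$ is a space-time white noise, formally preserves the law $\mu$ of the spatial white noise. The rescaling
$$u^\ell(t,x)=\ell^{1/2}u(\ell^{3/2}t,\ell x)\tag{1.2}$$
leaves the white noise and the nonlinearity unchanged, and it multiplies the dissipation by $\ell^{3/2-2\theta}$. So (1.1) is subcritical for $\theta>3/4$, critical for $\theta=3/4$ and supercritical for $\theta<3/4$. In the last case the nonlinearity dominates at small scales. The solution is then not a local perturbation of a Gaussian field, and the pathwise theories [Hai14, GIP15] do not apply.

Probabilistic methods reach further. Building on [GJ14], Gubinelli and Jara [GJ13] constructed stationary *energy solutions* for $\theta>1/2$ by compactness. Gubinelli and Perkowski proved uniqueness for $\theta=1$ in [GP18]. In [GP20] they constructed the generator on Fock space and obtained uniqueness for all $\theta>3/4$. Gräfner extended this to the critical case and obtained Markov selections for some supercritical equations; see [GPP24] and the references there. For $\theta<3/4$ we know of no earlier uniqueness theorem for (1.1), and for $\theta\le1/2$ the usual definition of the nonlinearity fails. In dimension two and higher, the scaling limits of regularized Burgers equations are Gaussian [CGT24, CMT25]. In dimension one they are not.

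The object that should replace the Gaussian field at small scales is the KPZ fixed point. It was constructed from exactly solvable models [MQR21, DOV22], and it is the large scale limit of (1.1) for $\theta=1$ [QS23, Vir20, Wu23]. Gonçalves and Jara [GJ18, Section 6.1], who derived the critical equation from particle systems, asked how the two are related.

The aim of this paper is a solution theory that covers all these cases. We replace $(-\Delta)^\theta$ by the Fourier multiplier $\sigma$ of an arbitrary symmetric Lévy process on the circle, possibly $\sigma=0$, and study
$$\partial_tu=-\sigma u+\partial_xu^2+\sqrt{2\sigma}\,\xi.\tag{1.3}$$
We prove the following.

- If $\sigma$ is replaced by $\sigma-\varepsilon\Delta$, the solutions converge as $\varepsilon\to0$. The error is $O(\varepsilon)$ at stationarity, and the transition probabilities converge from every continuous initial height (Theorem 4.2, Corollary 4.3, Theorem 5.3).
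- The limit is characterized without reference to approximations. It gives the unique *convex solution* of the backward equation, and it is the unique *entropy solution* of the martingale problem (Theorems 4.4 and 5.2). Its generator has an explicit core (Corollary 4.5).
- Its law is a Lipschitz function of $\sigma$, with a constant independent of the length of the circle (Theorem 5.3).
- The KPZ fixed point is the infinite volume limit of the entropy solution of the inviscid equation $\partial_tu=\partial_xu^2$. It is also a scaling limit of (1.1) for every $\theta\in(0,1]$ (Section 6).

Exact formulas enter only in Section 6, to identify the limit.

The argument runs as follows. Two equations of the form (1.3) have the same invariant measure and the same antisymmetric part of the generator. So the difference of their semigroups is a Dirichlet form, evaluated at a function $F$ of the future and a function $G$ of the past. The Cauchy–Schwarz inequality bounds this by a constant, which is not enough.

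Now write $u=\partial_xh$. Future heights are increasing and *convex* functions of $h$, while past heights are increasing and *concave* functions of $h$. Their gradients are positive measures, which concentrate near the maxima and the minima of $h$ respectively. We show that these two measures overlap on average no more than two uniform measures would (Proposition 3.4). This bounds the Dirichlet form independently of the viscosity.

The comparison of semigroups through a Dirichlet form is due to Quastel and Sarkar [QS23]. There one of the two processes is exactly solvable. Differentiating twice along a Gaussian interpolation is the method behind the convex correlation inequalities of Hu [Hu97] and Hargé [Har04]; we combine it with translation invariance. Section 2 follows [GP20, GPP24]. The logarithmic gain in Lemma 3.5 is an instance of Talagrand's use of hypercontractivity [Tal94]. The overall scheme is modelled on the theory of Kruzhkov and Kuznetsov for deterministic conservation laws [Kru70, Kuz76].

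The results have limitations. Uniqueness is proved on the circle and, in the supercritical case, only under the entropy condition. We do not treat $\theta>1$, where the maximum principle fails, nor strong solutions, nor the spatial mean of $h$. We expect that the inviscid solution is the derivative of the periodic KPZ fixed point of [BLL26, ACS26], but we prove only the infinite volume statement.

**Structure of the paper.** Section 2 represents the generator on Fock space and treats the case of strong dissipation. Section 3 introduces the domain and proves the correlation inequality. Section 4 solves the backward equation, and Section 5 solves the martingale problem. Section 6 deals with the KPZ fixed point.

**Notation.** Let $\mathbb T=\mathbb R/R\mathbb Z$ and $\mathbb K=\frac{2\pi}R\mathbb Z\setminus\{0\}$. We identify $u=\partial_xh$ with the class of $h$ in $\mathsf E=C(\mathbb T)/\mathbb R$, normed by $\max h-\min h$. The mean zero white noise $\mu$ is then the law of the Brownian bridge, and it has full support in $\mathsf E$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mu)$. Constants implicit in $\lesssim$ may depend on $R$.

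A *dissipation* is a finite positive measure $\kappa$ on $[0,R/2]$. Its symbol is
$$\sigma(k)=\int s_y(k)\,\kappa(dy),\qquad s_y(k)=\frac{2(1-\cos ky)}{y^2},\qquad s_0(k)=k^2 .$$
By the Lévy–Khintchine formula, these are the exponents of the symmetric Lévy processes on $\mathbb T$. The measure $\varepsilon\delta_0$ corresponds to $-\varepsilon\Delta$. For $0<\theta<1$, the operator $(-\Delta)^\theta$ corresponds to the density
$$c_\theta\,y^2\sum_{j\in\mathbb Z}|y+jR|^{-1-2\theta}\le C_\theta\,y^{1-2\theta}.\tag{1.4}$$
We call $\kappa$ *regular* if $\sigma(k)\gtrsim|k|^{3/2}$ on $\mathbb K$, and *viscous* if $\kappa(\{0\})>0$. Viscous dissipations are regular.

## 2 The Burgers generator

### 2.1 Representation and a priori estimates

Let $\mathcal P$ be the space of polynomials in finitely many Fourier coefficients of $u$. Let $\mathcal C$ be the space of functions $\Phi(u(\phi_1),\dots,u(\phi_d))$ with $\Phi\in C_b^\infty$ and $\phi_i\in C^\infty(\mathbb T)$. We write the Malliavin derivative as
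$$D_xF=R^{-1/2}\sum_{k\in\mathbb K}e^{ikx}a_kF,$$
and $F_{[j]}$ for the component of $F$ in the $j$-th chaos; see [Nua06].

The operator $\mathrm d\Gamma(v)=\sum_kv(k)a_k^*a_k$ multiplies the Fourier kernel of $F_{[j]}$ by $v(k_1)+\dots+v(k_j)$. We set
$$\mathcal N=\mathrm d\Gamma(1),\qquad\mathcal S_y=\mathrm d\Gamma(s_y),\qquad\mathcal S^\kappa=\mathrm d\Gamma(\sigma)=\int\mathcal S_y\,\kappa(dy).$$
Let $\mathcal K$ multiply the kernel by $\max_i|k_i|$. Let $\Pi_n$ be the projection onto polynomials of degree at most $n$ in the modes $|k|\le n$. Let $JF(u)=F(-u)$, so that $J=(-1)^{\mathcal N}$. All these operators are diagonal in the same basis.

With $\omega(k)=(1+|k|)^{1/2}\log(2+|k|)$, we define Hilbert spaces by the norms
$$\|F\|_{\mathcal H^\kappa_\alpha}=\|(1+\mathcal N)^\alpha(1+\mathcal S^\kappa)^{1/2}F\|,\qquad\|F\|_{\mathcal X}=\|(1+\mathcal N)^{-2}\omega(\mathcal K)F\|.$$
For viscous $\kappa$ the space $\mathcal H_\alpha^\kappa$ does not depend on $\kappa$, and we call it $\mathcal H_\alpha$. For regular $\kappa$ we have $\mathcal H_0^\kappa\subset\mathcal X$.

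Let $u^{(n)}$ be the projection of $u$ onto the modes $|k|\le n$. For $\varphi\in\mathcal P$ put $\mathcal G^n\varphi=\int\partial_x(u^{(n)})^2\,D_x\varphi\,dx$. Define
$$B(G,F)=\mathbb E\int(D_xD_xG)\,\partial_xD_xF\,dx=R^{-1/2}\sum_{p,q}i(p+q)\,\mathbb E\big[\overline{a_pa_qG}\;a_{p+q}F\big],$$
and let $B_n$ be the same sum restricted to $|p|,|q|\le n$.

**Lemma 2.1.** *For $\varphi\in\mathcal P$, $G\in L^2(\mu)$ and large $n$, we have $\langle G,\mathcal G^n\varphi\rangle=B(\varphi,G)-B_n(G,\varphi)$.*

*Proof.* We may assume $G\in\mathcal P$. Since $Y_x=\partial_xD_x\varphi$ has integral zero, we may replace $(u^{(n)})^2$ by its Wick square. Two Gaussian integrations by parts give
$$\langle G,\mathcal G^n\varphi\rangle=-B_n(G,\varphi)-\mathbb E\int\big(2D_xG\,D_xY_x+G\,D_xD_xY_x\big)\,dx .$$
By symmetry of the kernels, $2D_xY_x=\partial_x(D_xD_x\varphi)$ and $3D_xD_xY_x=\partial_x(D_xD_xD_x\varphi)$. The claim follows by integrating by parts in $x$. ∎

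We therefore define the antisymmetric form $\mathcal G$ and the generator $\mathcal L$ by
$$\langle G,\mathcal GF\rangle=B(F,G)-B(G,F),\qquad\mathcal L=\mathcal G-\mathcal S^\kappa.$$
The form $B$ pairs only $G_{[j+1]}$ with $F_{[j]}$. Hence $J\mathcal GJ=-\mathcal G$, and $J\mathcal LJ$ is the formal adjoint of $\mathcal L$.

**Lemma 2.2.** *(i) If $\kappa$ is regular, then*
$$|B(G_{[j+1]},F_{[j]})|\lesssim j^{1/2}\|(\mathcal S^\kappa)^{1/2}G_{[j+1]}\|\,\|(\mathcal S^\kappa)^{1/2}F_{[j]}\|.$$
*In particular, $\mathcal G$ is a bounded form on $\mathcal H^\kappa_{1/2}\times\mathcal H_0^\kappa$.*

*(ii) We have $|\langle G,\mathcal GF\rangle|\lesssim\|G\|_{\mathcal X}\|F\|_{\mathcal H_3}$. For $\varphi\in\mathcal P$ and $G\in\mathcal X$, the pairings $\langle G,\mathcal G^n\varphi\rangle$ converge to $\langle G,\mathcal G\varphi\rangle$ and are bounded by $C_\varphi\|G\|_{\mathcal X}$.*

*Proof.* For a positive symbol $v$ let $\tilde v(k)=k^2\sum_{p+q=k}(v(p)+v(q))^{-1}$. The Cauchy–Schwarz inequality with weight $v(p)+v(q)$ gives
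$$|B(G_{[j+1]},F_{[j]})|^2\lesssim j\,\langle G_{[j+1]},\mathrm d\Gamma(v)G_{[j+1]}\rangle\,\langle F_{[j]},\mathrm d\Gamma(\tilde v)F_{[j]}\rangle,\tag{2.1}$$
and the sums converge absolutely. For $v=|k|^{3/2}$ we have $\tilde v\lesssim|k|^{3/2}$, which proves (i).

For (ii) we use $\mathrm d\Gamma(\omega^2)\le\mathcal N\omega(\mathcal K)^2$. To bound $B(G,F)$, take $v=\omega^2$. Then $\tilde v\lesssim k^2$, because $\sum_p\omega(p)^{-2}<\infty$. To bound $B(F,G)$, take $v=k^2$. Then $\tilde v\lesssim|k|\lesssim\omega^2$. In both cases the factor lost in the $j$-th chaos is at most $C(1+j)$, which gives the estimate. The last claim follows from Lemma 2.1 and absolute convergence. ∎

### 2.2 Regular dissipations

**Definition 2.3.** A *weak solution* of the backward equation is a weakly continuous map $F:\mathbb R_+\to L^2(\mu)$ which is locally integrable in $\mathcal X$ and satisfies
$$\langle\varphi,F_t-F_0\rangle=\int_0^t\langle\varphi,\mathcal LF_s\rangle\,ds,\qquad\varphi\in\mathcal P.$$
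It has *finite energy* if $F\in L^2_{\rm loc}(\mathbb R_+;\mathcal H_0^\kappa)$.

**Proposition 2.4.** *Let $\kappa$ be regular. For every $f\in L^2(\mu)$ there is a unique finite energy solution $P_t^\kappa f$ with initial value $f$. The operators $P_t^\kappa$ form a strongly continuous semigroup, $(P_t^\kappa)^*=JP_t^\kappa J$, and*
$$\|P_t^\kappa f\|^2+2\int_0^t\|(\mathcal S^\kappa)^{1/2}P^\kappa_sf\|^2ds\le\|f\|^2.\tag{2.2}$$
*If $f\in\mathcal C$, then $P^\kappa f\in L^2_{\rm loc}(\mathbb R_+;\mathcal H_\alpha^\kappa)$ for all $\alpha$. If $\kappa$ and $\kappa'$ are viscous, then for all $f,g\in L^2(\mu)$*
$$\langle g,(P_t^\kappa-P_t^{\kappa'})f\rangle=-\int_0^t\big\langle(P^{\kappa'}_{t-s})^*g,\,(\mathcal S^\kappa-\mathcal S^{\kappa'})P_s^\kappa f\big\rangle\,ds.\tag{2.3}$$

*Proof.* 1. Solve the finite-dimensional equation $\partial_tF^n=\Pi_n\mathcal LF^n$ with $F_0^n=\Pi_nf$. By antisymmetry, (2.2) holds for $F^n$. For $F\in\mathcal P$, Lemma 2.2(i) gives
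$$|\langle(1+\mathcal N)^{2\alpha}F,\mathcal GF\rangle|\le\sum_j\big|(2+j)^{2\alpha}-(1+j)^{2\alpha}\big|\,|B(F_{[j+1]},F_{[j]})|\lesssim\|(1+\mathcal N)^{\alpha-1/4}(\mathcal S^\kappa)^{1/2}F\|^2 .$$
So the left side is at most $\frac12\|(1+\mathcal N)^\alpha(\mathcal S^\kappa)^{1/2}F\|^2+C_\alpha\|(\mathcal S^\kappa)^{1/2}F\|^2$. Together with (2.2), this bounds $F^n$ in $L^2_{\rm loc}(\mathcal H_\alpha^\kappa)$ in terms of $\|(1+\mathcal N)^\alpha f\|$, which is finite for $f\in\mathcal C$. The functions $\langle\varphi,F^n_t\rangle$ are equicontinuous. Any weak limit is therefore a finite energy solution with these bounds.

2. Let $F$ be any finite energy solution for $\kappa$. Suppose that $\kappa'=\kappa$ or that both are viscous. Let $JG$ be a solution from Step 1 for $\kappa'$, with $G_0=g\in\mathcal C$. Then
$$\frac d{ds}\langle\Pi_nG_{t-s},F_s\rangle=\langle\Pi_nG_{t-s},(\mathcal G-\mathcal S^\kappa)F_s\rangle+\langle\Pi_nF_s,(\mathcal G+\mathcal S^{\kappa'})G_{t-s}\rangle.$$
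We integrate and let $n\to\infty$. By Lemma 2.2(i) the two terms containing $\mathcal G$ converge, and their limits cancel. This gives
$$\langle g,F_t\rangle-\langle G_t,F_0\rangle=-\int_0^t\langle G_{t-s},(\mathcal S^\kappa-\mathcal S^{\kappa'})F_s\rangle\,ds.$$
For $\kappa'=\kappa$ we obtain uniqueness, the semigroup property and the formula for the adjoint. A weakly continuous contraction semigroup is strongly continuous. Finally, (2.3) extends from $g\in\mathcal C$ to $L^2(\mu)$ by (2.2). ∎

Consider processes that are continuous in probability and have $u_t\sim\mu$ for all $t$. We call such a process a *stationary energy solution* if
$$\mathbb E\Big|\int_s^tW(u_r)\,dr\Big|^2\lesssim(t-s)\,\|(\mathcal S^\kappa)^{-1/2}W\|^2\quad\text{for all centred }W\in\mathcal P,\tag{2.4}$$
and if for all $\varphi\in\mathcal P$ the process
$$\varphi(u_t)-\varphi(u_0)-\lim_n\int_0^t(\mathcal G^n-\mathcal S^\kappa)\varphi(u_r)\,dr$$
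is a martingale, the limit being taken in $L^2$. The stationary solutions of [GJ13, GP18, GP20] have these properties; see [GP20, Section 4.4].

**Lemma 2.5.** *If $\kappa$ is regular, every stationary energy solution is a Markov process with semigroup $P^\kappa$.*

*Proof.* Let $Z$ be a bounded function of the path up to time $s$. For $r\ge s$ write $\mathbb E[Z|u_r]=G_r(u_r)$, and put $G^\eta_r=\eta^{-1}\int_0^\eta G_{r+r'}\,dr'$. By (2.4) and duality, $G^\eta$ is bounded in $\mathcal H_0^\kappa$. By the martingale property, $r\mapsto JG^\eta_{s+r}$ is a finite energy solution. Hence $G_t^\eta=(P^\kappa_{t-s})^*G_s^\eta$. Letting $\eta\to0$ gives $\mathbb E[Zf(u_t)]=\mathbb E[Z\,P^\kappa_{t-s}f(u_s)]$. ∎

## 3 A domain of dominated functions

### 3.1 Height functionals

**Definition 3.1.** A *height functional of mass $m$* is an increasing map $\Lambda:C(\mathbb T)\to\mathbb R$ with $\Lambda(h+c)=\Lambda(h)+mc$ for all constants $c$. It *dominates* $F:\mathsf E\to\mathbb R$ if
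$$|F(h+\psi)-F(h)|\le\Lambda(h+\psi)-\Lambda(h)\qquad\text{for all }h\text{ and all }\psi\ge0.$$
Let $\mathcal D_m$ be the set of functions dominated by a convex height functional of mass $m$. Let $\mathcal D_m^{\rm inv}$ be the subset for which this functional can be chosen translation invariant, and let $\mathcal D^{\rm inv}=\bigcup_m\mathcal D_m^{\rm inv}$.

Passing from $\Lambda$ to $h\mapsto-\Lambda(-h)$ shows that $J\mathcal D_m$ consists of the functions dominated by a *concave* height functional of mass $m$.

**Lemma 3.2.** *(i) Functions in $\mathcal D_m$ are $m$-Lipschitz.*

*(ii) The sets $\mathcal D_m$ are convex, symmetric and increasing in $m$. If $F\in\mathcal D_m$ and $F'\in\mathcal D_{m'}$, then $F+F'\in\mathcal D_{m+m'}$. If moreover $|F|,|F'|\le1$, then $FF'\in\mathcal D_{m+m'}$. The same holds for $\mathcal D_m^{\rm inv}$.*

*(iii) For $f=\Phi(u(\phi_1),\dots,u(\phi_d))\in\mathcal C$ let $w_f=\sum_i\|\partial_i\Phi\|_\infty|\phi_i'|$. Then $f$ and $Jf$ belong to $\mathcal D_{\|w_f\|_1}\cap\mathcal D^{\rm inv}_{R\|w_f\|_\infty}$.*

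*(iv) If $m$-Lipschitz functions $F_n$ converge weakly in $L^2(\mu)$, then they converge strongly and pointwise to an $m$-Lipschitz function. The sets $\mathcal D_m$ and $\mathcal D_m^{\rm inv}$ are closed under such limits.*

*Proof.* For (i), subtract from $\psi$ its minimum and use $\Lambda(h+\psi)-\Lambda(h)\le m\max\psi$. For (ii), add or average the dominating functionals, and add a multiple of $\int h$ to increase the mass. For (iii), use the linear functionals $\int w_fh$ and $\|w_f\|_\infty\int h$.

In (iv), the values $F_n(0)$ are bounded because the means $\int F_n\,d\mu$ are. Normalize the dominating functionals by $\Lambda_n(0)=0$. Both families are equi-Lipschitz on separable spaces, so they converge pointwise along subsequences. All the defining properties pass to the limit, and $F_n$ converges in $L^2(\mu)$ by dominated convergence. The limit of $F_n$ is unique because $\mu$ has full support. ∎

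### 3.2 A correlation inequality

Lipschitz functions on $\mathsf E$ are Malliavin differentiable. For $0<y\le R/2$ put $\nabla_yF(x)=D_xF-D_{x+y}F$ and
$$\mathcal E_y(G,F)=\langle G,\mathcal S_yF\rangle=y^{-2}\,\mathbb E\int\nabla_yG\,\nabla_yF\,dx.$$

**Lemma 3.3.** *Let $F$ and $G$ be Lipschitz functions on $\mathsf E$. If $F$ is convex and translation invariant and $G$ is concave, then $\mathcal E_y(G,F)\le0$.*

*Proof.* We condition on the modes $|k|\le n$ and then apply $e^{-t\mathcal N}$ with small $t$. This preserves the assumptions, and it approximates $F$ and $G$ in the form domain of $\mathcal N$, where $\mathcal E_y$ is continuous. So we may assume that $F$ and $G$ are smooth functions, with bounded derivatives, of a standard Gaussian vector $X\in\mathbb R^d$. Translation by $y$ acts as an orthogonal matrix $O$, and $F\circ O=F$.

Let $b=O-I$. For $s\in[0,1]$ the matrix $I+sb$ is a contraction. Hence there is a standard Gaussian vector $Y_s$, jointly Gaussian with $X$, such that $\mathbb E[XY_s^{\mathsf T}]=I+sb$. Put $\phi(s)=\mathbb E[G(X)F(Y_s)]$. The Gaussian interpolation formula, applied twice, gives
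$$\phi'(s)=\mathbb E\big[\nabla G(X)\cdot b\,\nabla F(Y_s)\big],\qquad\phi''(s)=\mathbb E\,\mathrm{tr}\big(b^{\mathsf T}\nabla^2G(X)\,b\,\nabla^2F(Y_s)\big).$$
Since $b^{\mathsf T}\nabla^2G\,b\le0$ and $\nabla^2F\ge0$, the function $\phi$ is concave. Since $Y_0=X$ and $Y_1=O^{\mathsf T}X$, we have $\phi(0)=\phi(1)$. Therefore $\phi'(0)\ge0$, that is,
$$\mathbb E[\nabla G\cdot(O-I)\nabla F]\ge0.$$
The same holds with $O^{\mathsf T}$ in place of $O$. It remains to note that $y^2\mathcal E_y(G,F)=\mathbb E[\nabla G\cdot(2I-O-O^{\mathsf T})\nabla F]$. ∎

For a height functional $\Lambda$ of mass $m$, the function $\Lambda^\circ(h)=\Lambda(h)-\frac mR\int h$ is Lipschitz on $\mathsf E$. Put $\rho_y=\nabla_y\Lambda^\circ+my/R$.

The derivative of a Lipschitz function $F$ in a smooth direction $\psi$ is $\int D_xF\,\psi'(x)\,dx$. We take for $\psi$ a mollification of the indicator of $(x,x+y]$ and then remove the mollifier. If $\Lambda$ dominates $F$, this shows that almost surely and for almost every $x$
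$$|\nabla_yF(x)|\le\rho_y(x)\le m,\qquad\text{and}\qquad\int\rho_y\,dx=my.\tag{3.1}$$

**Proposition 3.4.** *Let $G\in J\mathcal D_{m'}$ and $0<y\le R/2$. Then*
$$|\mathcal E_y(G,F)|\le\frac{mm'}R\quad\text{if }F\in\mathcal D_m^{\rm inv},\qquad\qquad|\mathcal E_y(G,F)|\le\frac{mm'}y\quad\text{if }F\in\mathcal D_m.$$

*Proof.* Let the convex functional $\Lambda$ dominate $F$, and let the concave functional $\Lambda'$ dominate $G$. Write $\rho_y$ and $\rho_y'$ for the associated densities. By (3.1),
$$|\mathcal E_y(G,F)|\le y^{-2}\,\mathbb E\int\rho_y\rho_y'\,dx=\mathcal E_y(\Lambda'^\circ,\Lambda^\circ)+\frac{mm'}R.$$
If $\Lambda$ is translation invariant, the first term on the right is nonpositive by Lemma 3.3. In general, $\int\rho_y\rho'_y\,dx\le m\cdot m'y$. ∎

### 3.3 Regularity of dominated functions

The next lemma shows that $\mathcal LF$ is defined for $F\in\mathcal D^{\rm inv}$, even when there is no dissipation.

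**Lemma 3.5.** *If $F\in\mathcal D_m^{\rm inv}$, then $\|F\|_{\mathcal X}\lesssim\|F\|+m$.*

*Proof.* Let $\chi_j$ be the projection onto $\{2^j\le\mathcal K<2^{j+1}\}$. It suffices to consider $j\ge1$ so large that $y=2^{-j}\le R/2$. By translation invariance, $\mathbb E\rho_y(x)=my/R$. So (3.1) gives $\|\nabla_yF(x)\|_{L^p(\mu)}\le m(y/R)^{1/p}$.

For $2^j\le|k|<2^{j+1}$ we have $1-\cos ky\ge1-\cos1$. For $0<r\le1$, hypercontractivity [Nua06, Theorem 1.4.1] therefore gives
$$\|r^{\mathcal N}\chi_jF\|^2\lesssim\int\|r^{\mathcal N}\nabla_yF(x)\|^2dx\le\int\|\nabla_yF(x)\|^2_{L^{1+r^2}(\mu)}dx\lesssim m^2\,2^{-2j/(1+r^2)}.$$
We use $r=1$ on $\{\mathcal N\ge j/10\}$ and $r=1/2$ on its complement. This yields
$$\|(1+\mathcal N)^{-2}\chi_jF\|\lesssim m\big(j^{-2}2^{-j/2}+2^{j/10}2^{-4j/5}\big)\lesssim m\,j^{-2}2^{-j/2}.$$
Since $\omega(2^{j+1})\lesssim j2^{j/2}$, the sum defining $\|F\|^2_{\mathcal X}$ converges. ∎

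### 3.4 Propagation of convexity

**Proposition 3.6.** *Let $\kappa$ be viscous. Then $P_t^\kappa$ is a Markov operator that preserves $\mu$. It maps each of the following sets into itself: the $m$-Lipschitz functions, $\mathcal D_m$, and $\mathcal D_m^{\rm inv}$.*

*Proof.* 1. Let $\Psi$ be a random map of $C(\mathbb T)$ with these properties:

- each $h\mapsto\Psi h(x)$ is convex and increasing;
- $\Psi(h+c)=\Psi h+c$ for constants $c$;
- the law of $\Psi$ is invariant under conjugation by translations;
- the induced Markov kernel on $\mathsf E$ preserves $\mu$.

Then $\Psi$ is a contraction of $\mathsf E$, so $F\mapsto\mathbb E[F\circ\Psi]$ preserves Lipschitz constants. If $\Lambda$ dominates $F$, then
$$h\mapsto\mathbb E[\Lambda(\Psi h)-\Lambda(\Psi0)]$$
dominates $\mathbb E[F\circ\Psi]$. This functional has the same mass as $\Lambda$, and it inherits convexity and translation invariance.

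2. Write $\kappa=\varepsilon\delta_0+\kappa_0$ with $\varepsilon>0$. For the dissipation $\varepsilon\delta_0$, the stationary energy solution is the Cole–Hopf solution [BG97, GP18]. By Lemma 2.5, $P_\tau^{\varepsilon\delta_0}$ is thus induced by
$$\Psi h(x)=\varepsilon\log\int\mathcal Z_\tau(x,x')\,e^{h(x')/\varepsilon}dx',$$
where $\mathcal Z>0$ is the fundamental solution of the periodic stochastic heat equation.

The operator $e^{-\tau\mathcal S^{\kappa_0}}$ is induced by $\Psi h=p_\tau*h+\zeta$. Here $p_\tau$ is the transition probability of the Lévy process associated with $\kappa_0$, and $\zeta$ is a continuous stationary Gaussian function. Both maps are as in Step 1.

3. Let $\tau=t/n$. Starting from $f$, let $F^n$ evolve under $P^{\varepsilon\delta_0}$, and apply $e^{-\tau\mathcal S^{\kappa_0}}$ at each of the times $j\tau$. By (2.2), $F^n$ is bounded in $L^\infty(L^2(\mu))\cap L^2(\mathcal H_0)$. For $\varphi\in\mathcal P$,
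$$\langle\varphi,F^n_s-f\rangle=\int_0^s\langle\varphi,(\mathcal G-\varepsilon\mathcal S_0)F_r^n\rangle\,dr+\sum_{j\tau\le s}\langle(e^{-\tau\mathcal S^{\kappa_0}}-1)\varphi,F^n_{j\tau-}\rangle.$$
So these functions of $s$ are equicontinuous up to jumps of size $O(\tau)$. Moreover $(e^{-\tau\mathcal S^{\kappa_0}}-1)\varphi=-\tau\mathcal S^{\kappa_0}\varphi+O(\tau^2)$, and $\mathcal S^{\kappa_0}\varphi\in\mathcal P$. Hence every weak limit is a finite energy solution for $\kappa$, and $F^n_t\to P_t^\kappa f$ weakly. The claims now follow from Steps 1 and 2 and Lemma 3.2(iv). ∎

## 4 The Kolmogorov backward equation

### 4.1 Existence and stability

**Lemma 4.1.** *Let $\kappa$ and $\kappa'$ be viscous. For $f\in\mathcal D_m^{\rm inv}\cap\mathcal D_{m_1}$ and $g\in J\mathcal D_{m'}$,*
$$|\langle g,(P_t^\kappa-P_t^{\kappa'})f\rangle|\le t\,m'\int\min\Big(\frac mR,\frac{m_1}y\Big)\,|\kappa-\kappa'|(dy).\tag{4.1}$$

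*Proof.* By Proposition 3.6 we have $F=P_s^\kappa f\in\mathcal D_m^{\rm inv}\cap\mathcal D_{m_1}$ and $G=JP_{t-s}^{\kappa'}Jg\in J\mathcal D_{m'}$. For almost every $s$ both lie in $\mathcal H_0$. The integrand in (2.3) then equals $\int\langle G,\mathcal S_yF\rangle\,(\kappa-\kappa')(dy)$. For $y>0$ we apply Proposition 3.4. The bound extends to $y=0$ by dominated convergence, because $s_y\le s_0$ and $s_y\to s_0$. ∎

We call a weak solution $F$ *convex* if for every $T$ there is an $m$ with $F_t\in\mathcal D_m^{\rm inv}$ for all $t\le T$.

**Theorem 4.2.** *For every dissipation $\kappa$, including $\kappa=0$, the limit*
$$P_t^\kappa=\lim_{\varepsilon\to0}P_t^{\kappa+\varepsilon\delta_0}$$
*exists strongly on $L^2(\mu)$. It is a strongly continuous Markov semigroup that preserves $\mu$, and $(P_t^\kappa)^*=JP_t^\kappa J$. Proposition 3.6 and the estimates (2.2) and (4.1) hold for all dissipations. For $f\in\mathcal D^{\rm inv}$, the map $t\mapsto P_t^\kappa f$ is a convex solution. For regular $\kappa$ the semigroup agrees with that of Proposition 2.4.*

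*Proof.* For $f,g\in\mathcal C$, the numbers $\langle g,P_t^{\kappa+\varepsilon\delta_0}f\rangle$ are Cauchy as $\varepsilon\to0$, by (4.1). Since the operators are contractions, they converge weakly. By Proposition 3.6 and Lemma 3.2(iv), they converge strongly on Lipschitz functions, and hence on $L^2(\mu)$. The semigroup property, the formula for the adjoint, Proposition 3.6, (2.2) and (4.1) all pass to the limit.

For $f\in\mathcal D_m^{\rm inv}$, the functions $P_s^{\kappa+\varepsilon\delta_0}f$ are bounded in $\mathcal X$ by Lemma 3.5. So they converge weakly in $\mathcal X$. By Lemma 2.2(ii) we may pass to the limit in Definition 2.3. The limiting equation gives weak continuity in $t$, and therefore strong continuity of the semigroup. If $\kappa$ is regular, this solution has finite energy by (2.2), so it is the one from Proposition 2.4. ∎

**Corollary 4.3.** *The semigroup $P^\kappa$ is given by transition probabilities $\pi_t^\kappa(h,\cdot)$, defined for every $h\in\mathsf E$ and $1$-Lipschitz in $h$ for the Wasserstein distance $W_1$. If $\kappa_n\to\kappa$ in total variation, then $\pi_t^{\kappa_n}(h,\cdot)\to\pi_t^\kappa(h,\cdot)$ weakly for every $h$.*

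*Proof.* As a Markov operator on a Polish space, $P_t^\kappa$ has a kernel defined almost everywhere. A countable family of $1$-Lipschitz functions determines $W_1$, so this kernel is $1$-Lipschitz on a set of full measure. That set is dense, and the kernel extends by completeness. The Chapman–Kolmogorov equations extend by continuity. The last claim follows from (4.1) and Lemma 3.2(iv). ∎

### 4.2 Uniqueness

**Theorem 4.4.** *For every dissipation $\kappa$, every convex solution $F$ satisfies $F_t=P_t^\kappa F_0$.*

*Proof.* Fix $t$, and let $F_s\in\mathcal D_m^{\rm inv}$ for $s\le t$. By Lemma 3.5, $F$ is bounded in $\mathcal X$ on $[0,t]$. Let $g\in\mathcal C$, say $g\in J\mathcal D_{m'}$. We test $F$ against the viscous solution
$$G_s=\frac1\eta\int_0^\eta(P^{\kappa+\varepsilon\delta_0}_{s+r})^*g\,dr,\qquad\varepsilon,\eta>0.$$
By Proposition 3.6 and Lemma 3.2, $G_s\in J\mathcal D_{m'}$.

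By Proposition 2.4, both $G$ and $\partial_sG$ belong to $L^2_{\rm loc}(\mathcal H_3)$, and
$$(\mathcal S^\kappa+\varepsilon\mathcal S_0)G=-\mathcal GG-\partial_sG.\tag{4.2}$$
The right side lies in $L^2_{\rm loc}(\mathcal X^*)$ by Lemma 2.2(ii). The operators $\mathcal S^\kappa$ and $\mathcal S_0$ are nonnegative and diagonal, and the norm of $\mathcal X^*$ is diagonal too. So $\mathcal S^\kappa G$ and $\mathcal S_0G$ lie separately in $L^2_{\rm loc}(\mathcal X^*)$.

The equation for $F$ gives
$$\frac d{ds}\langle\Pi_nG_{t-s},F_s\rangle=-\big\langle F_s,\ \Pi_n(\partial_sG)_{t-s}+(\mathcal G+\mathcal S^\kappa)\Pi_nG_{t-s}\big\rangle.$$
Since $\Pi_n\to I$ strongly on $\mathcal H_3$ and on $\mathcal X^*$, we may integrate and let $n\to\infty$. By (4.2),
$$\langle G_0,F_t\rangle-\langle G_t,F_0\rangle=\varepsilon\int_0^t\langle F_s,\mathcal S_0G_{t-s}\rangle\,ds.$$
For almost every $s$ the last pairing is an absolutely convergent sum. It therefore equals $\lim_{y\to0}\mathcal E_y(G_{t-s},F_s)$, and Proposition 3.4 bounds it by $mm'/R$. Letting $\eta\to0$, we obtain
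$$|\langle g,F_t-P_t^{\kappa+\varepsilon\delta_0}F_0\rangle|\le\varepsilon\,t\,mm'/R.$$
Now let $\varepsilon\to0$. ∎

**Corollary 4.5.** *The space $\mathcal D(\mathcal L)=\{F\in\mathcal D^{\rm inv}:\mathcal LF\in\mathcal D^{\rm inv}\}$ is a core for the generator of $P^\kappa$, and the generator acts on it as $\mathcal L$.*

*Proof.* For $F\in\mathcal D(\mathcal L)$, the map $t\mapsto F+\int_0^tP_s^\kappa\mathcal LF\,ds$ is a convex solution. By Theorem 4.4 it equals $P_t^\kappa F$. So $F$ lies in the domain of the generator, which maps it to $\mathcal LF$. Moreover $\mathcal LP_t^\kappa F=P_t^\kappa\mathcal LF$, so $\mathcal D(\mathcal L)$ is invariant under the semigroup. It is dense, because it contains $\eta^{-1}\int_0^\eta P_s^\kappa f\,ds$ for all $f\in\mathcal C$. A dense invariant subspace of the domain is a core [EK86, Proposition 1.3.3]. ∎

## 5 The martingale problem

### 5.1 Existence and uniqueness

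**Definition 5.1.** Let $(u_t)_{t\ge0}$ be continuous in probability, with $u_t\sim\mu$ for all $t$. We call $u$ an *entropy solution* of (1.3) if the following holds for every $s\ge0$ and every finite product $Z=\prod_if_i(u_{t_i})$ with $f_i\in\mathcal C$ and $t_i\le s$.

(i) For all $\varphi\in\mathcal P$ and $t\ge s$,
$$\lim_{n\to\infty}\mathbb E\Big[Z\Big(\varphi(u_t)-\varphi(u_s)-\int_s^t(\mathcal G^n-\mathcal S^\kappa)\varphi(u_r)\,dr\Big)\Big]=0.$$

(ii) There is an $m$ such that for all $r\ge s$ we have $\mathbb E[Z|u_r]=G_r(u_r)$ with $G_r\in J\mathcal D_m^{\rm inv}$.

Condition (i) is the martingale problem, with the nonlinearity defined as a weak limit. Condition (ii) is the entropy condition. It holds if the past heights can be generated from the present one by independent random maps that are increasing and concave, commute with constants, and are translation covariant in law. Up to the symmetry $h_t\mapsto-h_{T-t}$, this is a familiar property of viscosity solutions: for a convex Hamiltonian they are increasing and convex functions of their initial data. The Markov property is not assumed.

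**Theorem 5.2.** *For every dissipation $\kappa$ there is an entropy solution, and its law is unique. It is the stationary Markov process with semigroup $P^\kappa$.*

*Proof.* Assume (ii). By Lemmas 3.5 and 2.2(ii), condition (i) is then equivalent to
$$\langle\varphi,G_t-G_s\rangle=\int_s^t\langle G_r,\mathcal L\varphi\rangle\,dr,\qquad\varphi\in\mathcal P.$$
This says that $r\mapsto JG_{s+r}$ is a convex solution.

For an entropy solution, Theorem 4.4 thus gives $G_t=(P^\kappa_{t-s})^*G_s$. In other words, $\mathbb E[Zf(u_t)]=\mathbb E[Z\,P^\kappa_{t-s}f(u_s)]$ for all $f\in L^2(\mu)$. This determines the law.

Conversely, consider the stationary Markov process given by Corollary 4.3. It is continuous in probability because $P^\kappa$ is strongly continuous. For $t_1\le\dots\le t_n$,
$$G_r=(P^\kappa_{r-t_n})^*\big(f_n(P^\kappa_{t_n-t_{n-1}})^*(\cdots f_1)\big).$$
Condition (ii) follows from Lemma 3.2 and Theorem 4.2. Condition (i) follows because $JG_{s+r}=P_r^\kappa JG_s$ is a convex solution. ∎

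### 5.2 Dependence on the dissipation

We write $\mathbb E^\kappa$ for expectations under the law of the entropy solution.

**Theorem 5.3.** *Let $t_1\le\dots\le t_n$ and $f_i\in\mathcal C$ with $|f_i|\le1$, and put $A_p=\sum_i\|w_{f_i}\|_{L^p(\mathbb T)}$. For all dissipations $\kappa,\kappa'$ and every $R$,*
$$\Big|\mathbb E^\kappa\prod_if_i(u_{t_i})-\mathbb E^{\kappa'}\prod_if_i(u_{t_i})\Big|\le(t_n-t_1)\,A_1\int\min\Big(A_\infty,\frac{A_1}y\Big)\,|\kappa-\kappa'|(dy).$$

*Proof.* Replace $P^\kappa$ by $P^{\kappa'}$ on one time interval after the other. The $i$-th difference is
$$\big\langle g,(P^\kappa_{t_{i+1}-t_i}-P^{\kappa'}_{t_{i+1}-t_i})f\big\rangle,$$
where $f=f_{i+1}P^\kappa_{t_{i+2}-t_{i+1}}(\cdots f_n)$ and $g=f_i(P^{\kappa'}_{t_i-t_{i-1}})^*(\cdots f_1)$. By Lemma 3.2 and Theorem 4.2, we have $f\in\mathcal D^{\rm inv}_{RA_\infty}\cap\mathcal D_{A_1}$ and $g\in J\mathcal D_{A_1}$. Apply (4.1) and sum over $i$. ∎

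### 5.3 Relation with energy solutions

**Proposition 5.4.** *If $\sigma(k)\gtrsim|k|^{2\theta}$ for some $\theta>1/2$, the entropy solution is a stationary energy solution. If $\theta\ge3/4$, it is the only one.*

*Proof.* Let $W\in\mathcal P$ be centred. Let $F^n$ be the Galerkin approximation from Proposition 2.4, for the dissipation $\kappa+\varepsilon\delta_0$ and the initial value $W$. For large $n$, the function $\psi_t=\int_0^tF_s^n\,ds$ solves the same equation with source $W$. Hence
$$\int_0^t\|(\mathcal S^\kappa)^{1/2}\psi_s\|^2ds\le\int_0^t\langle W,\psi_s\rangle\,ds.$$
By the Cauchy–Schwarz inequality, the right side is then at most $t\|(\mathcal S^\kappa)^{-1/2}W\|^2$. Letting $n\to\infty$ and then $\varepsilon\to0$ gives
$$\mathbb E^\kappa\Big|\int_0^tW(u_r)\,dr\Big|^2=2\int_0^t\!\!\int_0^s\langle W,P_r^\kappa W\rangle\,dr\,ds\le2t\,\|(\mathcal S^\kappa)^{-1/2}W\|^2.$$
This is (2.4). Since $\sum_p\sigma(p)^{-1}<\infty$, the argument for (2.1) with $v=\sigma$ shows that $\mathcal G^n\varphi$ is Cauchy in the norm $\|(\mathcal S^\kappa)^{-1/2}\cdot\|$. So the time integrals in Definition 5.1(i) converge in $L^2$, and (i) becomes the martingale property. The last claim is Lemma 2.5. ∎

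## 6 The KPZ fixed point

Let $\mathfrak L$ be the directed landscape [DOV22], and let $\mathfrak b$ be an independent two-sided Brownian motion with variance $2$. The stationary KPZ fixed point and its rescaled derivative are
$$\mathfrak h(t,x)=\sup_{x'}\big(\mathfrak b(x')+\mathfrak L(0,x';t,x)\big),\qquad\mathfrak u_t=2^{-1/2}\partial_x\mathfrak h(2^{3/2}t,\cdot).$$

Let $v^\varepsilon$ be the stationary Cole–Hopf solution on $\mathbb R$ of
$$\partial_tv=\varepsilon\Delta v+\partial_xv^2+\sqrt{2\varepsilon}\,\partial_x\xi.$$
We use two known facts.

- For fixed $\varepsilon$, the stationary periodic solutions of this equation converge locally in law to $v^\varepsilon$ as $R\to\infty$. This is a standard consequence of the mild formulation of the stochastic heat equation.
- As $\varepsilon\to0$, the process $v^\varepsilon$ converges to $\mathfrak u$ in finite-dimensional distributions. This follows from [Wu23, Theorem 1.8], applied conditionally on $\mathfrak b$; see also [QS23, Vir20]. That theorem gives the locally uniform convergence in law of the rescaled KPZ equation to the KPZ fixed point, for continuous initial data of at most linear growth.

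Consider an observable $\mathcal O(u)=\prod_if_i(u_{t_i})$ as in Theorem 5.3, built from test functions in $C_c^\infty(\mathbb R)$. It makes sense on every sufficiently large circle, and $A_1$ and $A_\infty$ do not depend on $R$. Put
$$\|\kappa\|_*=\int\min(1,y^{-1})\,\kappa(dy).$$

**Theorem 6.1.** *Let $u^j$ be the entropy solution with dissipation $\kappa_j$ on a circle of length $R_j\to\infty$. Then*
$$\limsup_{j\to\infty}|\mathbb E\,\mathcal O(u^j)-\mathbb E\,\mathcal O(\mathfrak u)|\le C_{\mathcal O}\limsup_{j\to\infty}\|\kappa_j\|_*.$$

*Proof.* By Theorem 5.3, replacing $\kappa_j$ by $\varepsilon\delta_0$ changes the expectation by at most $C_{\mathcal O}(\|\kappa_j\|_*+\varepsilon)$, uniformly in $R_j$. Let $j\to\infty$ and then $\varepsilon\to0$. ∎

**Corollary 6.2.** *The following processes converge to $\mathfrak u$ in finite-dimensional distributions.*

*(i) The entropy solution of the inviscid equation $\partial_tu=\partial_xu^2$, as $R\to\infty$.*

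*(ii) For $0<\theta<3/4$, the rescaled entropy solution $u^\ell$ of (1.1) on a fixed circle, as $\ell\to0$.*

*(iii) For $\theta=3/4$, the process $u(t/\lambda)$ as $\lambda,R\to\infty$. Here $u$ is the stationary energy solution of (1.1) with nonlinearity $\lambda\partial_xu^2$.*

*(iv) For $3/4<\theta\le1$, the rescaled stationary energy solution $u^\ell$ of (1.1), as $\ell\to\infty$ and $R/\ell\to\infty$.*

*Moreover, $|\mathbb E\,\mathcal O(v^\varepsilon)-\mathbb E\,\mathcal O(\mathfrak u)|\le C_{\mathcal O}\,\varepsilon$. Thus the stationary Burgers equation on the line, rescaled at time $T$, approaches $\mathfrak u$ at rate $T^{-1/3}$.*

*Proof.* Part (i) and the last estimate are the cases $\kappa_j=0$ and $\kappa_j=\varepsilon\delta_0$ of Theorem 6.1. The rescaling (1.2) with $\ell^{3/2}=T$ turns viscosity $1$ into viscosity $T^{-1/3}$.

Definition 5.1 is covariant under (1.2). By Proposition 5.4, the processes in (ii)–(iv) are therefore entropy solutions with a symbol $\nu|k|^{2\theta}$, on circles of length $R'\to\infty$. By (1.4),
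$$\|\kappa\|_*\le C_\theta\,\nu\Big(1+\int_1^{R'}y^{-2\theta}dy\Big).$$
In (iii) and (iv) the integral is bounded, and $\nu=1/\lambda$ or $\nu=\ell^{3/2-2\theta}$ tends to zero. In (ii) we have $\nu=\ell^{3/2-2\theta}$ and $R'=R/\ell$. The right side is then $O(\ell^{3/2-2\theta}+\ell^{1/2}|\log\ell|)$, which also tends to zero. ∎
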